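# Functoriality from $G_2$ to $GL_7$ for cohomological automorphic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every cohomological discrete automorphic representation of a group of type $G_2$ over a totally real field lifts to $GL_7$. We assume no genericity, no condition at a finite place, and no non-vanishing of a theta lift. We list the possible Arthur parameters, determine when the standard $L$-function has poles, and construct $G_2$-valued Galois representations. For the stable tempered parameters we prove Arthur's multiplicity formula and the Ramanujan conjecture at every place. Over any number field, we show that the only obstruction to the lift is a simple zero of the standard $L$-function at $s=1$.

## 1. Introduction

Let $F$ be a number field, $G$ an $F$-form of $G_2$, and $\mathrm{st}$ the seven-dimensional representation of $G_2(\mathbb C)$. A discrete automorphic representation $\pi$ of $G(\mathbb A)$ has Satake parameters $c(\pi)$ and an infinitesimal character $\zeta(\pi)$.

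For cuspidal $\pi$ on the split group, Gurevich and Segal [GuS] proved that $L^S(s,\pi,\mathrm{st})$ has a pole at $s=2$ exactly when $\pi$ has a non-zero Rallis–Schiffmann lift. They were guided by Arthur's conjectures, which explain every pole through a lift to $GL_7$. We say that $\pi$ *lifts to $GL_7$* if some orthogonal Arthur parameter $\psi$ of rank 7 (see §2) has Satake parameters $\mathrm{st}(c(\pi))$ almost everywhere and infinitesimal character $\mathrm{st}(\zeta(\pi))$.

### Previous results

Segal [Seg] proved the meromorphic continuation of $L^S(s,\pi,\mathrm{st})$. The weak lift is known for globally generic cusp forms, through the theta lift to $PGSp_6$ [GRS, CKPSS]. Hundley and Liu [HL] constructed the descent in the other direction. For other forms, such as those on the compact group studied by Gross and Savin [GrS], this method requires the non-vanishing of a global theta lift, which is not known in general.

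Gan and Savin [GS2] proved the local Langlands correspondence. Takanashi [Tak] proved its endoscopic character identities, and the multiplicity formula for discrete generic parameters coming from $PGL_3$ or $SO_4$. The triality trace formula is studied in [Ga, Tak, Du], and further work of Gan, Shin and Takanashi is announced in [Ga]. To my knowledge, the lift was open even for quaternionic modular forms and for the compact form over $\mathbb Q$.

### New results

For $F$ totally real, call $\pi$ *cohomological* if $\zeta(\pi)$ is the infinitesimal character of a finite-dimensional representation. This includes every $\pi$ that is discrete series at infinity.

**Theorem 1.** *Let $F$ be totally real and let $\pi$ be a cohomological discrete automorphic representation of $G(\mathbb A)$.*

1. *$\pi$ lifts to $GL_7$. Its parameter $\psi$ has one of the following shapes. Here $\tau,\tau_1,\tau_2$ are cuspidal on $GL_2$, with central characters satisfying $\omega_\tau=\omega_{\tau_1}\omega_{\tau_2}=1$.*
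   - (i) *a cuspidal representation of $GL_7$;*
   - (ii) *$\omega\boxplus\mu$, with $\omega$ the character of a CM quadratic extension and $\mu$ cuspidal on $GL_6$;*
   - (iii) $\mathrm{Ad}\,\tau_1\boxplus(\tau_1\boxtimes\tau_2)$;
   - (iv) $\tau[2]\boxplus\mathrm{Ad}\,\tau$;
   - (v) $\tau[2]\boxplus[3]$;
   - (vi) $[7]$.
2. *For every $\iota:\mathbb C\simeq\overline{\mathbb Q}_\ell$ there is a continuous homomorphism $\mathrm{Gal}_F\to G_2(\overline{\mathbb Q}_\ell)$ whose semisimplified Frobenius classes are $\iota c(\pi_v)$ for almost all $v$. In cases (i)–(iii), $\pi_v$ is tempered for almost all $v$.*
3. *For $S$ large, $L^S(s,\pi,\mathrm{st})$ is entire in cases (i)–(iv), and non-zero at $s=1$ in cases (i)–(iii).*

Case (vi) is the trivial representation. So for cohomological cusp forms on the split group, the Rallis–Schiffmann lifts of [GuS] are the only ones whose $L$-function has a pole anywhere.

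**Theorem 2.** *Let $F$ be totally real. Let $\psi$ have shape (i) or (ii), with Satake parameters in $\mathrm{st}(G_2(\mathbb C))$ almost everywhere and with infinitesimal character $\mathrm{st}(\zeta)$ for a regular integral $\zeta$. Then each local parameter of $\psi$ is $\mathrm{st}\circ\phi_v$ for a unique tempered parameter $\phi_v$ of $G_2$. For every form $G$, the near-equivalence class of $\psi$ in the discrete spectrum is*
$$L^2_\psi(G)\simeq{\bigotimes_v}'\ \bigoplus_{\pi_v\in\Pi_{\phi_v}(G)}d(\pi_v)\,\pi_v .$$

Here $\Pi_{\phi_v}(G)$ is the $L$-packet, and $d(\pi_v)$ is the dimension of the associated representation of the component group. This is Arthur's multiplicity formula. In particular, every representation of type (i) or (ii) is tempered at every place, and its lift is compatible with the local correspondence at every place. The remaining tempered case (iii) is the $SO_4$ case, treated for the split group in [Tak].

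**Theorem 3.** *Let $F$ be any number field and $\pi$ any discrete automorphic representation of $G(\mathbb A)$. Exactly one of the following holds.*

(a) *$\pi$ lifts to $GL_7$. Its parameter is generic or is one of*
$$\tau[2]\boxplus\mathrm{Ad}\,\tau,\qquad \tau[2]\boxplus[3],\qquad \rho_E[3]\boxplus\det\rho_E,\qquad [7].$$
*Here $\tau$ is generic of rank 2 with trivial central character, and $1\boxplus\rho_E$ is attached to an étale cubic algebra $E$.*

(b) *$\mathrm{st}(c(\pi))$ is not automorphic on $GL_7$. The function $L^S(s,\pi,\mathrm{st})$ is holomorphic and non-zero for $\mathrm{Re}\,s>1$, and has a simple zero at $s=1$.*

In particular, (a) holds for every CAP representation. I do not exclude (b) for non-cohomological forms, and I do not prove the multiplicity formula for non-generic parameters.

### Method

The triality trace formula leads only to $GL_8$. The subgroups $G_2$ and $PGL_3$ of $Spin_8(\mathbb C)$ share a maximal torus. Hence no single Satake parameter distinguishes $1\oplus\mathrm{st}$ from the adjoint representation of $PGL_3$. The main problem is to split the trivial character off the rank 8 parameter.

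We do this on the Galois side. An orthogonal Shimura variety shows that the eight-dimensional Galois representations are pure and crystalline (§4). For a positive density of primes $\ell$, purity then forces an invariant line. Potential automorphy turns this line into a pole of an $L$-function (§5). The choice of $\ell$ adapts an idea of Patrikis and Taylor [PT]. The argument of §3 follows the pattern of [Sh], and the use of triality follows [CG, Ga, Tak].

We use the stable twisted trace formula [MW] and Arthur's classification [A13]. Their remaining hypotheses are supplied by the preprints [AGIKMS, HD]. Only Theorem 2 uses [Tak].

## 2. Notation

A *generic parameter* is an isobaric sum of unitary cuspidal representations. It is *orthogonal* (resp. *symplectic*) if it is a sum of pairs $\mu\boxplus\mu^\vee$ and of self-dual cuspidal representations of that type.

An *Arthur parameter* is a sum $\boxplus_d\,\rho_d[d]$ with each $\rho_d$ generic, where
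$$\rho[d]=\rho|\cdot|^{(d-1)/2}\boxplus\dots\boxplus\rho|\cdot|^{(1-d)/2},\qquad [d]=1[d].$$
It is orthogonal if $\rho_d$ is orthogonal for odd $d$ and symplectic for even $d$.

We use these results of Jacquet–Shalika and Shahidi:

- An isobaric representation is determined by almost all of its Satake parameters.
- The Satake eigenvalues of a generic parameter satisfy $q_v^{-1/2}<|\alpha|<q_v^{1/2}$.
- For generic $\rho,\rho'$, the order of the pole of $L^S(s,\rho\times\rho'^\vee)$ at $s=1$ is the number $\langle\rho,\rho'\rangle$ of pairs of isomorphic cuspidal summands.

We also use the lifts $\mathrm{Ad}$ and $\boxtimes$ for $GL_2$ (Gelbart–Jacquet, Ramakrishnan) and cyclic base change (Arthur–Clozel).

A matrix in $GL_8$ has *type $G_2$* if its eigenvalues are $1,1,x^{\pm1},y^{\pm1},(xy)^{\pm1}$. This condition is Zariski closed. By inspection:

**(2.1)** If such a matrix has the eigenvalue $-1$, then its eigenvalues are stable under negation. In particular its trace is $0$.

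**(2.2)** If $u,u'$ are two of its eigenvalues, counted with multiplicity, with $|u|,|u'|>1$, then its eigenvalues are $1,1,u^{\pm1},u'^{\pm1},w^{\pm1}$, where $w=uu'$ or $w=u/u'$.

A parameter $\Psi$ of rank 8 has type $G_2$ if almost all of its Satake parameters do. A self-dual conjugacy class of determinant $-1$ has the eigenvalue $-1$. So (2.1) gives:

**(2.3)** If $\Psi$ has type $G_2$ and $\eta$ is the central character of a self-dual sub-sum of $\Psi$, then $\Psi\otimes\eta\simeq\Psi$.

## 3. Proof of Theorem 3

### The trace formulas

Let $G^*$ be the split form of $G_2$. For an octonion algebra $O$, the group $H_O=PGSO(O)$ carries a triality automorphism $\theta$. Write $H$ for the split form.

The elliptic endoscopic groups of $G$ are $G^*$, $SO_4$ and $PGL_3$. Those of $H_O\theta$ are $G^*$, $SO_4$ and $SL_3$ [Ga, §3]. The duals of the latter three in $Spin_8(\mathbb C)$ are $G_2(\mathbb C)$, its subgroup $SO_4(\mathbb C)$, and $PGL_3(\mathbb C)$. Each eight-dimensional irreducible representation of $Spin_8$ restricts to $1\oplus\mathrm{st}$ on $G_2$ and to $\mathrm{Ad}$ on $PGL_3$.

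Fix a large finite set of places $S$. A *datum* $x=(c,\zeta)$ consists of Satake parameters outside $S$ and an infinitesimal character. Let $I_x$ be the $x$-part of the discrete part of the trace formula. Let $\mathcal S_x^Y$ be the sum of the stable discrete parts for $Y$ over the data that map to $x$.

These distributions on the $F_S$-points are *admissible* combinations of irreducible characters: finitely many terms occur at each level. The stabilizations [A03], [MW, X.8.1] give
$$I^G_x=\mathrm{Trans}\,\mathcal S^{G^*}_x+\tfrac12\mathrm{Trans}\,\mathcal S^{SO_4}_x+\tfrac13\mathrm{Trans}\,\mathcal S^{PGL_3}_x,\tag{3.1}$$
$$I^{H_O\theta}_x=a_1\mathrm{Trans}\,\mathcal S^{G^*}_x+a_2\mathrm{Trans}\,\mathcal S^{SO_4}_x+a_3\mathrm{Trans}\,\mathcal S^{SL_3}_x,\tag{3.2}$$
with constants $a_i>0$.

The transfer factor for $G^*$ in (3.2) is constant, because the endoscopic element is $1$ and all restricted roots come from $G^*$. So, up to a non-zero constant, a stable character $\Theta$ transfers to $\Theta\circ N$, where $N$ is the norm map.

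**Lemma 3.1.** *If $\mathcal S^{G^*}_x\ne0$, then its transfer to $H\theta$ is non-zero.*

*Proof.* At a finite place, the transfer of test functions is onto the space of stable orbital integrals of $G^*$. The argument is that of [A13, Cor. 2.1.2]. Both spaces are filtered by the vanishing of constant terms, with graded pieces $\mathcal I_{\rm cusp}(\widetilde M)^{W(\widetilde M)}$ and $\mathcal{SI}_{\rm cusp}(M')^{W(M')}$. The twisted Levi subspaces $\widetilde M$ correspond bijectively to the Levi subgroups $M'$ of $G^*$, with the same relative Weyl groups. By [MW, I.4.12], $\mathcal I_{\rm cusp}(\widetilde M)$ maps onto the part of $\mathcal{SI}_{\rm cusp}(M')$ fixed by the automorphisms of the endoscopic datum. This automorphism group is $Z(\widehat M)\widehat M'$, and it acts trivially because all the groups are split.

At an archimedean place, every strongly regular element of $G^*$ is a norm. Indeed, each maximal torus of $G^*$ has the form $T_\theta$ with $T^\theta$ a maximal torus of $H^\theta$. The isogeny $T^\theta\to T_\theta$ has degree 3, so it is onto on real points. Thus $\Theta\mapsto\Theta\circ N$ is injective on stable virtual characters.

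Fixing test functions at the finite places of $S$ leaves a finite sum of archimedean characters. The two statements therefore prove the lemma. ∎

Call $x$ *elementary* if $\mathrm{st}(x)$ is the datum of
$$\mathrm{Ad}\,\tau_1\boxplus(\tau_1\boxtimes\tau_2)\qquad\text{or}\qquad1\boxplus\sigma\boxplus\sigma^\vee,$$
for Arthur parameters $\tau_i$ of rank 2 and $\sigma$ of rank 3, with $\omega_{\tau_1}\omega_{\tau_2}=\omega_\sigma=1$.

Automorphic representations of $SO_4$ and $SL_3$ arise by restriction from $GSO_4$ and $GL_3$. Their proper elliptic endoscopic groups are tori, which contribute automorphic inductions [HS]. Therefore:

- the terms $\mathcal S^{SO_4}_x$ and $\mathcal S^{PGL_3}_x$, and the terms of $I_x^G$ from proper Levi subgroups, vanish unless $x$ is elementary;
- $\mathcal S^{SL_3}_x$ vanishes unless $x$ is the adjoint of the datum of an Arthur parameter of rank 3.

**Proposition 3.2.** *Let $x$ be the datum of $\pi$. Then $1\oplus\mathrm{st}(x)$ is either*

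(A) *the datum of an orthogonal Arthur parameter $\Psi$ of rank 8, or*

(B) *the adjoint of the datum of a unitary cuspidal representation $\sigma$ of $GL_3$.*

*Proof.* If $x$ is elementary, (A) holds. Otherwise $I^G_x$ is the character of a non-zero representation. So $\mathcal S_x^{G^*}\neq0$ by (3.1). By Lemma 3.1 and (3.2), either $I_x^{H\theta}\ne0$ or $\mathcal S_x^{SL_3}\neq0$.

In the first case, $x$ comes from a unitary discrete automorphic representation of a Levi subgroup of $H$, possibly $H$ itself. Pull it back along $SO_8\to H$ and apply [A13, Thm. 1.5.2]. This gives (A).

In the second case, $x$ comes from a parameter $\sigma$ of rank 3. If $\sigma$ is cuspidal, (B) holds. If $\sigma=\chi[3]$, take $\Psi=[5]\boxplus[3]$. If $\sigma=\tau\boxplus\chi$, take $\Psi=1\boxplus\mathrm{Ad}\,\tau\boxplus\tau\chi^{-1}\boxplus\tau^\vee\chi$. ∎

**Lemma 3.3.** *In case (A), if $\Psi$ is not generic, then $\Psi=1\boxplus\psi$ with $\psi$ in the list of Theorem 3(a).*

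*Proof.* Write $\Psi=\boxplus\rho_d[d]$. It has type $G_2$. We go through the orthogonal partitions of 8, working at an unramified place with residue field of order $q$.

*Partitions $4^2$ and $2^4$.* No eigenvalue has absolute value 1, which is impossible.

*Partition $5\,1^3$.* This contradicts (2.2), applied to the eigenvalues of absolute values $q^2$ and $q$.

*Partition $3\,1^5$.* The eigenvalue of absolute value $q$ would be a product of two eigenvalues of absolute value less than $q^{1/2}$, which is impossible.

*Partitions $7\,1$, $5\,3$ and $3\,2^2\,1$.* Exactly two eigenvalues have absolute value 1, so both equal 1. Thus $\Psi$ is $1\boxplus[7]$, or $[5]\boxplus[3]$, or $1\boxplus\tau[2]\boxplus[3]$.

*Partition $2^2\,1^4$.* Let $t^{\pm1}$ be the eigenvalues of $\tau=\rho_2$. Apply (2.2) to $q^{1/2}t^{\pm1}$. Since $q$ is not an eigenvalue of $\rho_1$, we get $\rho_1=1\boxplus\mathrm{Ad}\,\tau$.

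*Partition $3^2\,1^2$.* Here $\rho_3=\mathrm{Ind}_K^F\chi$, for a quadratic étale algebra $K$ and a unitary Hecke character $\chi$ of $K$ trivial on $\mathbb A^\times$. By (2.2),
$$\rho_3\boxplus\rho_1=\rho_3\boxtimes\rho_3^\vee=\mathrm{Ind}\,1\boxplus\mathrm{Ind}\,\chi^2 .$$
Hence $\chi^3=1$ and $\rho_1=\mathrm{Ind}\,1$. This gives $\psi=\rho_E[3]\boxplus\det\rho_E$.

It remains to exclude $[5]\boxplus[3]$. Let $I_Q(s)$ be the degenerate principal series of $G^*(F_v)$ for the non-Heisenberg maximal parabolic. It is irreducible for $1/2<s<5/2$, and has the trivial quotient at $s=5/2$ ([Mu]; see [GS1, §3]). For this $\Psi$ we would have $\pi_v=I_Q(3/2)$. If that representation were unitary, the whole interval would be unitary. This contradicts property (T). ∎

*Proof of Theorem 3.* If (A) holds and $1$ is a summand of $\Psi$, then (a) holds. By Lemma 3.3, two cases remain.

Suppose $\Psi$ is generic without the summand $1$. Then $L^S(s,\pi,\mathrm{st})=L^S(s,\Psi)/\zeta_F^S(s)$, which has the analytic properties in (b). By uniqueness of isobaric decompositions, $\mathrm{st}(c(\pi))$ is not automorphic.

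In case (B), $L^S(s,\pi,\mathrm{st})=L^S(s,\sigma\times\sigma^\vee)/\zeta_F^S(s)^2$, which again has those properties. Suppose $\mathrm{st}(c(\pi))=c(\Pi)$ with $\Pi$ isobaric. The zero at $s=1$ shows that $\Pi$ is not a generic parameter. So $\Pi$ has a summand $\mu|\cdot|^e$ with $\mu$ unitary and $e>0$. Since $\sigma_v$ is unitary, this forces $|\mathrm{tr}\,c(\sigma_v)|\ge q_v^{e/2}-2$ for almost all $v$. That contradicts the convergence of $L^S(s,\sigma\times\sigma^\vee)$ for $\mathrm{Re}\,s>1$. ∎

## 4. Purity in rank 8

In §§4–5, $F$ is totally real, $\pi$ is cohomological, and we assume that (b) holds. We will reach a contradiction.

At each real place $\nu$, the eigenvalues of $\mathrm{st}(\zeta_\nu)$ are $0,\pm k_1,\pm k_2,\pm k_3$. The $k_i=k_{\nu,i}$ are integers satisfying
$$k_1=k_2+k_3,\qquad k_2>k_3>0 .$$
Case (B) is impossible. Indeed, the real part of the infinitesimal character of a unitary representation of $GL_3(\mathbb R)$ is symmetric about $0$, and this would force $k_2=k_3$. So $\Psi$ exists, is generic, and does not contain $1$.

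A character $z^p\bar z^{p'}$ in $\Psi_\nu|_{\mathbb C^\times}$ has $p,p'\in\mathbb Z$ and $|p+p'|<1$. Put $I_k=\mathrm{Ind}_{\mathbb C^\times}^{W_{\mathbb R}}(z/\bar z)^k$. Since $\det\Psi_\nu=1$,
$$\Psi_\nu=I_{k_1}\oplus I_{k_2}\oplus I_{k_3}\oplus1\oplus\mathrm{sgn}.\tag{4.1}$$
It follows that the cuspidal summands of $\Psi$ are distinct, self-dual and orthogonal.

By (b), $\pi$ is not residual, so it is cuspidal. It contributes to cuspidal cohomology by [Sa]. Hence the characteristic polynomials of the $c(\Psi_v)$ have coefficients in a number field. Let $E$ be the field generated by those coefficients.

We use the following result for each summand $\mu$ of $\Psi$.

**(Gal)** For each $\iota:\mathbb C\simeq\overline{\mathbb Q}_\ell$ there is a semisimple orthogonal representation $r_{\mu,\iota}$ of $\mathrm{Gal}_F$. Its Frobenius eigenvalues away from $S$ and $\ell$ are those of $\iota c(\mu_v)$, and its Sen weights are given by the infinitesimal character of $\mu$.

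For regular $\mu$ this is [BLGGT, Thm. 2.1.1]. Otherwise $\mu$ is weakly regular and odd in the sense of [FP, §9]. Existence and the weights are then [BP, Thm. 6.11.2]. Orthogonality is the sign theorem of [BW], applied over a CM quadratic extension that preserves cuspidality and the Zariski closure of the image.

Call a semisimple compatible system *good* if it is pure of weight 0 at almost all places and crystalline above $\ell$ for almost all $\ell$. By [BLGGT, Thm. 2.1.1], the system $r_\mu$ is good when $\mu$ is regular. The same holds for a regular algebraic conjugate self-dual cuspidal representation of $GL_3$ over a CM field.

Put $r=r_\iota=\bigoplus_\mu r_{\mu,\iota}$. Let $\Gamma$ be the Zariski closure of its image, and $T$ a maximal torus of $\Gamma$. Every element of $\Gamma$ has type $G_2$. Since $T$ is irreducible, its weights are
$$0,\ 0,\ \pm x_1,\ \pm x_2,\ \pm x_3,\qquad x_1=x_2+x_3.\tag{4.2}$$
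The semisimple part of the Sen operator attached to $\nu$ is conjugate into $\mathrm{Lie}\,T$. So the six weights $\pm x_i$ are distinct and non-zero, and we may label them so that $x_i$ takes the value $k_{\nu,i}$ on that operator. In particular, the multiplicity of $0$ in the infinitesimal character of a summand $\mu$ does not depend on $\nu$.

**Proposition 4.1.** *The system $(r_\iota)$ is good.*

*Proof.* **Step 1: a criterion.** Let $\mathcal H$ be a good system over a finite extension $L$ of $F$. Let $\mathcal G$ be the Zariski closure of the image of $\mathrm{Gal}_L$ on $r\oplus\mathcal H$. Suppose that, for one $\iota$, the weights of a maximal torus of $\mathcal G$ on $r$ lie in the lattice generated by its weights on $\mathcal H$. We claim that $r$ is then good.

By Serre [Se], the extension cut out by $\pi_0(\mathcal G)$ does not depend on $\iota$. Enlarge $L$ so that $\mathcal G$ is connected for every $\iota$. The maximal torus, with its weights on the two summands, is also independent of $\iota$: it is determined by the Zariski closure of the pairs of Frobenius characteristic polynomials.

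So for every $\iota$, the kernel of $\mathcal G\to GL(\mathcal H)$ meets a maximal torus trivially. It is therefore trivial, and $r|_{\mathrm{Gal}_L}$ lies in the tensor category generated by $\mathcal H$. Hence $r|_{\mathrm{Gal}_L}$ is good. Purity descends to $F$, and the crystalline property descends at primes unramified in $L$. This proves the claim.

**Step 2: $\Psi$ is not cuspidal.** At most one summand is irregular, and such a summand has even rank. Let $A$ be the sum of the regular summands. If $A$ has rank at least 4, then $r_A$ involves two of the three pairs $\pm x_i$. Step 1 applies with $\mathcal H=r_A$.

Otherwise $\Psi=A\boxplus B$, with $A$ and $B$ cuspidal of ranks 2 and 6. By (4.1), the central character of $A$ defines a CM extension $K$. By (2.3), the base change of $B$ is $B_K=Y\boxplus Y^c$, with $Y$ cuspidal on $GL_3$.

At each complex place, the exponents of $Y$ are $0$ and two non-zero integers of different absolute values. So $Y$ is regular algebraic and not self-dual. Hence $Y^\vee\simeq Y^c$. Thus $r|_{\mathrm{Gal}_K}$ is good, and so is $r$.

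**Step 3: $\Psi$ is cuspidal. Construction of a Shimura variety.** Fix a real place $\nu$ and put $k_i=k_{\nu,i}$ and $k_4=0$. Choose a totally real cyclic cubic extension $F'/F$. The base change $\Psi'$ of $\Psi$ is cuspidal, since $3\nmid8$.

Choose two places $\nu_1,\nu_2$ of $F'$ above $\nu$. There is a quadratic space $U$ over $F'$ of dimension 8 which is split at all finite places, has signature $(6,2)$ at $\nu_1$ and $\nu_2$, and is positive definite at the other real places. It exists because the discriminant is trivial everywhere and the Clifford invariant is non-trivial at exactly two places.

The group $\mathbf G=\mathrm{Res}_{F'/\mathbb Q}SO(U)$ has a projective Shimura variety $\mathrm{Sh}$ of dimension 12. Let $\xi$ be the algebraic representation of $\mathbf G$ whose infinitesimal character is that of $\Psi'$. Let $W$ be the $c(\Psi')$-eigenspace of the Hecke operators in
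$$H^{12}_{\text{ét}}(\mathrm{Sh}_{\overline{\mathbb Q}},\mathcal L_\xi)(6),$$
at a small enough level, for one fixed large prime $\ell$.

The group $SO(6,2)$ has four discrete series $\delta_1,\dots,\delta_4$ with this infinitesimal character. The cohomology of $\delta_i$ has Hodge types $(3\pm k_i,3\mp k_i)$.

Taïbi [Taï] proved Arthur's multiplicity formula for regular algebraic infinitesimal characters on inner forms like $SO(U)$, which are quasi-split at all finite places. Since $\Psi'$ is cuspidal, the formula imposes no sign condition. So every $\delta_i\otimes\delta_j$ at $(\nu_1,\nu_2)$ contributes to $W$. The formula holds up to local outer automorphisms, but these change neither our Satake parameters nor these Hodge types.

Apply the de Rham comparison theorem with coefficients [DLLZ], as in [KS]. It shows that, for the embedding determined by $\iota$:

**(4.3)** Every integer $\pm k_i\pm k_j$, with $1\le i,j\le4$, is a Hodge–Tate weight of $W$.

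**Step 4: geometry and the congruence relation.** Deligne's construction [De, 2.3.10] gives a Shimura datum of Hodge type with a central surjection $\mathbf G_1\to\mathbf G$. One takes the subgroup with rational similitude in $(\mathrm{Res}\,GSpin(U)\times\mathrm{Res}_{K'/\mathbb Q}\mathbb G_m)/\mathrm{Res}_{F'/\mathbb Q}\mathbb G_m$, where $K'/F'$ is a CM extension.

Finitely many Hecke translates of Shimura varieties for $\mathbf G_1$ form a finite étale cover of $\mathrm{Sh}$. On this cover, $\mathcal L_\xi$ is a summand of a Tate twist of the cohomology of a power of the universal abelian scheme. Hence, over a large Galois number field $L$, the representation $W^{ss}$ is a summand of
$$\mathcal H=H^{2m}_{\text{ét}}(X_{\overline{\mathbb Q}},\overline{\mathbb Q}_\ell)(m)^{ss}$$
for some smooth projective variety $X$ and some $m$. As $\ell$ varies, $\mathcal H$ forms a good system, by the theorems of Deligne and Faltings.

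The Eichler–Shimura relation for Shimura varieties of Hodge type says that Frobenius at a good prime is annihilated by the Hecke polynomial on cohomology with constant coefficients. See [Wu], and [DHKZ] for integral and torsion coefficients.

This extends to $\mathcal L_\xi$ up to nilpotence. The reduction of $\mathcal L_\xi$ modulo $\ell^n$ becomes constant at a deeper level at $\ell$. By Hochschild–Serre, the 13th power of the relation holds on $H^{12}(\mathcal L_\xi/\ell^n)$ for every $n$.

For our datum, the Hecke polynomial at a prime split in $L$ belongs to the tensor product of the standard representations at $\nu_1$ and $\nu_2$. Both places lie over $\nu$. By Chebotarev's theorem:

**(4.4)** For every $g\in\mathrm{Gal}_L$, each eigenvalue of $g$ on $W$ is an eigenvalue of $r(g)\otimes r(g)$.

**Step 5: conclusion.** Condition (4.4) is Zariski closed. So every weight on $W^{ss}$ of a maximal torus of $\mathcal G$ is a sum of two weights from (4.2).

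By (4.3), one such sum takes the value $k_1+k_2$ on the Sen operator. It can only be $x_1+x_2$. Another takes the value $k_1$. It is $x_1+0$ or $x_2+x_3$, so it equals $x_1$. These two weights generate all the $x_i$, and Step 1 applies. ∎

## 5. Splitting off the trivial character

Enlarge $S$ so that purity holds outside it, and redefine $E$ accordingly. By purity and self-duality, $E$ is totally real.

Let $F^0/F$ be the extension cut out by $\pi_0(\Gamma)$. It is independent of $\iota$. By (4.2) and Chebotarev's theorem, there is a place $v_0\notin S$, split in $F^0$, such that $c(\Psi_{v_0})$ has six distinct eigenvalues different from 1.

Let $M$ be the Galois closure over $\mathbb Q$ of the field generated by $F$, $E$ and these eigenvalues. By purity, $M$ is a CM field, and complex conjugation inverts each of the eigenvalues.

Let $\mathcal P$ be the set of large primes $\ell$ whose Frobenius in $\mathrm{Gal}(M/\mathbb Q)$ is complex conjugation. This set has positive density, and its primes split completely in $F$.

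**Lemma 5.1.** *If $\ell\in\mathcal P$, then some $n\in N_\Gamma(T)$ acts on $T$ by inversion.*

*Proof.* Let $V$ be the space of $r$, and let $\gamma\in\mathrm{Gal}(\overline{\mathbb Q}_\ell/\mathbb Q_\ell)$ lift Frobenius. It fixes $\iota(E)$, so $r^\gamma\simeq r$. Thus there is a $\gamma$-semilinear bijection $\Sigma$ of $V$ that commutes with $r(\mathrm{Gal}_F)$. It normalizes $\Gamma$.

Choose $T$ to contain the semisimple part $t$ of $r(\mathrm{Frob}_{v_0})$. The eigenspaces of $t$ are the weight spaces $V_x$ of $T$. The map $\Sigma$ commutes with $t$, and $\gamma$ inverts the eigenvalues of $t$. Hence $\Sigma V_x=V_{-x}$.

Let $h:\mathbb G_m\to T$ be conjugate to the Hodge–Tate cocharacter at a place $u\mid\ell$. The preceding paragraph gives
$$\Sigma h(a)\Sigma^{-1}=h(\gamma a)^{-1}.$$
For an algebraic matrix representation $\kappa$ of $\Gamma$, define another one by $\kappa'(g)=\gamma^{-1}\kappa(\Sigma g\Sigma^{-1})$. Then $\kappa'\circ r=\gamma^{-1}\circ\kappa\circ r$. Since $F_u=\mathbb Q_\ell$, conjugating the coefficients does not change Hodge–Tate weights. So $\kappa\circ h$ and $\kappa'\circ h$ have the same weights.

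By the displayed formula, the weights of $\kappa'\circ h$ are those of $\kappa\circ h^{-1}$. Thus $h(2)$ and $h(2)^{-1}$ have the same trace in every representation of $\Gamma$. They are therefore conjugate in $\Gamma$, and hence by some $n\in N_\Gamma(T)$. Since $h(2)$ separates the weights, $nV_x=V_{-x}$ for all $x$. ∎

**Lemma 5.2.** *If $\ell\in\mathcal P$, then $r=1\oplus r_7$, where $r_7$ has distinct Hodge–Tate weights and every irreducible summand of $r_7$ is orthogonal.*

*Proof.* Let $Z=V^T$, a non-degenerate plane. The element $n$ swaps the two isotropic lines in each of the three planes $V_x\oplus V_{-x}$. So it has determinant $-1$ on each of them. Since $\det n=1$, it acts on $Z$ as a reflection. Let $Z^+$ be its fixed line. We show that $\Gamma$ fixes $Z^+$.

First, the centralizer $C$ of $T$ acts trivially on $Z$. For $m\in C$ and general $t\in T$, the element $mt$ has no eigenvalue 1 on the six weight lines. So both of its eigenvalues on $Z$ equal 1. As $C/T$ is finite, $m$ is the identity on $Z$.

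Next, $n$ is central in $N_\Gamma(T)/C$. So the image of $N_\Gamma(T)$ in $O(Z)$ lies in $\{\pm1,\pm n\}$. Suppose some $m\in N_\Gamma(T)$ acted on $Z$ by $-1$. By (2.1), $\mathrm{tr}(mt)$ would vanish for all $t\in T$. But the constant term of this function of $t$ is $\mathrm{tr}(m|Z)=-2$. Hence the image is $\{1,n\}$, and $N_\Gamma(T)$ fixes $Z^+$.

Finally, let $\beta$ be a root of $\Gamma^0$, with rank one subgroup $\Gamma_\beta$ and reflection $s_\beta$. Suppose $\Gamma_\beta$ does not fix $Z$ pointwise. The non-zero weights have multiplicity one, so $Z$ generates a $\Gamma_\beta$-module $1\oplus\mathrm{Sym}^{2j}$ with $j\ge1$.

If $T$ has rank 2, then (4.2) forces $j=1$, and $s_\beta$ is non-trivial on $Z$. If $T$ has rank 1, then $s_\beta\in nC$. In both cases $s_\beta$ acts on $Z$ as $n$ does. So the line fixed by $\Gamma_\beta$ is $Z^+$.

The groups $\Gamma_\beta$ and $N_\Gamma(T)$ generate $\Gamma$. Hence $r=1\oplus r_7$, and $r_7$ has distinct weights. Each irreducible summand of $r_7$ is a sum of weight lines that is stable under $n$. It is therefore non-degenerate for the quadratic form. ∎

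We now use two theorems on Galois representations.

**(Irr)** [PSW, Thm. 1.2]. Consider a semisimple compatible system over a number field, defined over the completions of a coefficient field and crystalline at almost all $\ell$ with bounded Hodge–Tate weights. For a density one set of primes $\ell$, each of its absolutely irreducible summands has irreducible reduction.

**(PA)** [BLGGT, Thm. 4.5.1, Cor. 4.5.2, Lemma 1.4.3]. Let $F$ be totally real and let $\ell\ge2(d+1)$ be unramified in $F$. Let $\varrho:\mathrm{Gal}_F\to O_d(\overline{\mathbb Q}_\ell)$ be unramified almost everywhere and crystalline above $\ell$, with distinct Hodge–Tate weights in an interval of length $\ell-2$. Assume that $\bar\varrho$ is irreducible on $\mathrm{Gal}_{F(\mu_\ell)}$. Then $\varrho$ becomes cuspidal automorphic over a totally real Galois extension, which can be chosen linearly disjoint from any given finite extension.

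*End of the proof that $\pi$ lifts.* A fixed multiple of $r\oplus(r\otimes r)$ is defined over the completions of $E$, because Schur indices are bounded by the dimension. By Proposition 4.1, (Irr) applies to it. Choose a large $\ell\in\mathcal P$ in the resulting density one set. Let $\varrho$ be an irreducible summand of $r_7$. Then $\bar\varrho$ is irreducible.

Suppose $\bar\varrho$ is reducible on $\mathrm{Gal}_{F(\mu_\ell)}$. Then $\bar\varrho\otimes\bar\varrho^\vee$ contains a non-trivial character of $\mathrm{Gal}(F(\mu_\ell)/F)$, which is ramified above $\ell$. By (Irr), it is the reduction of a character $\chi$ in $\varrho\otimes\varrho^\vee$. Since $\varrho\otimes\chi\simeq\varrho$, the character $\chi$ has finite order. It is also crystalline, hence unramified above $\ell$. This is a contradiction.

So (PA) applies to $\varrho$. Choose the extension so that $\varrho$ stays irreducible. Brauer induction and solvable descent [BLGGT, Lemma 2.2.2] give
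$$L^{S'}(s,\varrho)=\prod_jL^{S'}(s,\Pi_j)^{n_j},\qquad n_j\in\mathbb Z,$$
where $S'=S\cup\{u\mid\ell\}$ and the $\Pi_j$ are unitary cuspidal representations of rank $\dim\varrho$ over finite extensions of $F$.

If $\dim\varrho>1$, each factor is holomorphic and non-zero at $s=1$. If $\dim\varrho=1$, then $\varrho^2=1$ and its $L$-function has no zero at $s=1$. Therefore
$$L^{S'}(s,\Psi)=\zeta_F^{S'}(s)\,L^{S'}(s,r_7)$$
has a pole at $s=1$. This contradicts the assumption that $1$ is not a summand of $\Psi$. Hence (b) is impossible, and $\pi$ lifts to $GL_7$. ∎

## 6. The rest of Theorem 1

**Shapes.** Suppose $\psi$ is not generic. In the list of Theorem 3, regularity excludes $\rho_E[3]\boxplus\det\rho_E$, and integrality forces $\tau$ to be cuspidal. This gives (iv)–(vi).

Suppose $\psi$ is generic. By the argument for (4.1), $\psi_\nu=I_{k_1}\oplus I_{k_2}\oplus I_{k_3}\oplus\mathrm{sgn}$. So $\psi$ is a sum of $e$ distinct orthogonal cuspidal summands, none of them trivial.

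Assume first that no non-empty sub-sum of even rank has trivial central character. Then the $2^{e-1}$ even sub-sums have distinct central characters. By (2.3), each of these characters is a summand of $1\boxplus\psi$. So $\psi$ has at least $2^{e-1}-1$ summands of rank one. As $\psi$ has rank 7, this forces $e\le2$, and we get (i) or (ii).

Otherwise $\psi=A\boxplus B$, where $B$ has non-zero even rank and trivial central character. Rank 2 is impossible for a sum of distinct orthogonal summands, and rank 6 would give $A=1$. So $B$ has rank 4. By [A13] for $SO_4$, we have $B=\tau_1\boxtimes\tau_2$ with $\tau_i$ cuspidal and $\omega_{\tau_1}\omega_{\tau_2}=1$.

Put $A_i=\mathrm{Ad}\,\tau_i$; each is multiplicity-free. Type $G_2$ implies that $c(A_v)$ equals $c(A_{1,v})$ or $c(A_{2,v})$ for almost all $v$. Comparing Rankin–Selberg $L$-functions gives
$$\langle A,A\rangle+\langle A_1,A_2\rangle=\langle A,A_1\rangle+\langle A,A_2\rangle .$$
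If $A$ is cuspidal, it follows that $A=A_1$ or $A=A_2$.

If not, then $A=\eta\boxplus D$ with $D$ cuspidal of rank 2. Suppose neither $A_i$ contains $D$. The left side is at least 2, so both $A_i$ contain $\eta$. Then the left side is at least 3 and the right side is 2, a contradiction. So some $A_i$ contains $D$, and $A_i=A$ by comparing central characters. This gives (iii).

**Galois representations.** For generic $\psi$ all summands are regular. So (Gal) gives a semisimple representation into $SO_7(\overline{\mathbb Q}_\ell)$. In cases (iv)–(vi), we obtain one from the Galois representation of the Hilbert modular form $\tau$ and the cyclotomic character.

Every element of the Zariski closure of the image has the characteristic polynomial of an element of $G_2$. A maximal torus acts with distinct weights, since the Hodge–Tate weights are distinct.

Chenevier [Ch] proved that a subgroup of $SO_7$ which acts semisimply and has such characteristic polynomials is conjugate into $G_2$, with the exception of three finite groups and certain subgroups of $GO_2$. In each exception a maximal torus has repeated weights. This proves the existence statement in part 2. Temperedness follows from purity.

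**$L$-functions.** In cases (i)–(iv), no cuspidal constituent of $\psi$ is a power of $|\cdot|$. Part 3 follows from the theorems of Godement–Jacquet and Jacquet–Shalika. ∎

## 7. Proof of Theorem 2

### Local results

For a tempered parameter $\phi$ of $G^*(F_v)$, put $\Theta_\phi=\sum_{\pi\in\Pi_\phi}d(\pi)\,\mathrm{tr}\,\pi$. For general $\phi$, define $\Theta_\phi$ using standard modules. We use the following results. At finite places they come from [GS2, Tak], with [A96] for the spanning statement. At real places they are due to Langlands, Shelstad and Mezo [Me].

**(L1)** The parameter $\phi$ is determined by $\mathrm{st}\circ\phi$. Every admissible stable combination of characters is uniquely an admissible combination of the $\Theta_\phi$.

**(L2)** For tempered $\phi$, the function $\Theta_\phi\circ N$ is a combination of twisted characters of tempered representations of $H(F_v)$ whose pullbacks to $SO_8$ have parameter $1\oplus\mathrm{st}\circ\phi$.

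**(L3)** For finite $v$, this combination is the sum, with coefficients 1, of the canonical extensions of the members of a finite packet $\Pi^H_\phi$. This packet has a generic member. It contains every tempered representation all of whose outer conjugates pull back to the parameter $1\oplus\mathrm{st}\circ\phi$.

The transfer in [Tak] is $\Theta\mapsto\Theta\circ N$ with no extra constant, as one checks on unramified principal series.

Let $\psi$ be as in Theorem 2, let $x=(c,\zeta)$ be the corresponding datum, and put $\Psi=1\boxplus\psi$. As in §6, the Galois representation of $\psi$ takes values in $G_2$. Local-global compatibility and purity [BLGGT, Thm. 2.1.1] give the tempered parameters $\phi_v$. They are unique by (L1).

The shape of $\psi$ shows that no datum with Satake parameters $c$ is elementary. No such datum comes from $SL_3$ either: a cuspidal $\sigma$ is excluded by the pole of $L^S(s,\Psi)$ at $s=1$, and the other $\sigma$ by the shape of $\psi$. By Proposition 3.2, every $\pi$ with $c(\pi)=c$ has $\zeta(\pi)=\zeta$.

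Thus only $\mathcal S=\mathcal S^{G^*}_x$ survives on the right sides of (3.1) and (3.2). Since $\Psi$ is a discrete parameter, only the discrete spectrum contributes to the left sides.

### Step 1: $\mathcal S=m\bigotimes_{v\in S}\Theta_{\phi_v}$ for an integer $m\ge0$

Expand $\mathcal S$ using (L1). Transfer commutes with parabolic induction. So by (L2), different parameters transfer to non-zero combinations of disjoint sets of twisted standard characters. The transferred sum is still admissible, because packets are finite, disjoint and compatible with induction.

By [A13, Thm. 1.5.2], $I^{H\theta}_x$ involves only tempered representations whose pullbacks to $SO_8$ have parameter $\Psi_v$. Twisted standard characters are linearly independent. So only $(\phi_v)$ occurs in $\mathcal S$. By (3.1), its coefficient $m$ is the multiplicity in $L^2(G^*)$ of a packet member with all $d(\pi_v)=1$.

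By (3.1), it remains to prove that $m=1$ for all large $S$.

### Step 2: the trace of triality on a multiplicity space

Let $H^c=H_O$ for the totally definite octonion algebra $O$.

**Lemma 7.1.** *Let $H'$ be $H$ or $H^c$. Let $\Pi$ be a $\theta$-stable irreducible representation of $H'(\mathbb A)$ with datum $x$, generic at every place where $H'$ is split. If its multiplicity space $\mathcal M$ in the discrete spectrum is non-zero, then $|\mathrm{tr}(\theta\mid\mathcal M)|=1$.*

*Proof.* Let $J$ be the corresponding form of $SO_8$, and let $\lambda$ be the similitude character modulo squares. Let $\mathcal Y$ be the group of Hecke characters $\eta$ with $\eta^2=1$ and $\Pi\otimes(\eta\circ\lambda)\simeq\Pi$. Looking at a half-spin representation, we see that such an $\eta$ satisfies $\Psi\otimes\eta\simeq\Psi$. So $\eta$ is a summand of $\Psi$. Hence $\mathcal Y$ is trivial or equals $\{1,\omega\}$.

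The restriction of $\Pi$ to $J(\mathbb A)$ is multiplicity-free, by uniqueness of Whittaker models. Let $\Pi_0$ be an irreducible constituent, and let $H_0$ be its stabilizer, an open subgroup of $H'(\mathbb A)$. By Clifford theory, $H'(F)H_0$ is the common kernel of the characters in $\mathcal Y$.

Since $\Psi$ has a summand of odd rank, $\Pi_0$ has multiplicity at most one in the discrete spectrum of $J$ [A13, Taï]. Let $j\in\mathcal M$. If the functions in $j(\Pi_0)$ all vanish on $J(\mathbb A)$, then they vanish on $H'(F)H_0$. So if $\mathcal Y$ is trivial, then $\dim\mathcal M=1$, and we are done.

If $\mathcal Y=\{1,\omega\}$, multiplication by $\omega\circ\lambda$ induces an involution $A$ of $\mathcal M$. On each of its eigenspaces, $j(\Pi_0)$ is supported on a single coset of $H'(F)H_0$. The same argument, applied to $\Pi_0$ or a conjugate, shows that each eigenspace has dimension at most one.

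We may therefore assume that $\dim\mathcal M=2$ and that $A$ is not scalar. The three $\theta$-conjugates of $\omega\circ\lambda$ have product 1. So the three $\theta$-conjugates of $A$ have scalar product. If $\theta$ were scalar on $\mathcal M$, then $A^3=A$ would be scalar. Hence the eigenvalues of $\theta$ are two distinct cube roots of unity, and their sum has absolute value 1. ∎

### Step 3: $m\le1$

For data with no other endoscopic contribution, (3.2) says that $I_x^{H^c\theta}$ is a constant multiple of $\mathcal S^{G^*}_x\circ N$. The constant does not depend on the datum. The datum of the trivial representation shows that it equals 1.

At a real place, $\Theta_{\phi_\nu}$ agrees on elliptic elements with the finite-dimensional character of infinitesimal character $\zeta_\nu$. By Jantzen's twisted character formula [Ja], $\Theta_{\phi_\nu}\circ N$ is the twisted character of an irreducible representation $\xi_\nu$ of $H^c(F_\nu)$.

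Let $\Pi$ have components $\xi_\nu$ at the real places and the generic member of $\Pi^H_{\phi_v}$ at the finite places. By (L3), its twisted character has coefficient $m$ in $I_x^{H^c\theta}$. That coefficient is also the trace of $\theta$ on the multiplicity space of $\Pi$. Lemma 7.1 gives $m\le1$.

### Step 4: $m\ne0$

In case (i), the identity $\wedge^3\mathrm{st}=\mathrm{st}\oplus\mathrm{Sym}^2\mathrm{st}$ shows that $L^S(s,\psi,\wedge^3)$ has a pole at $s=1$. By [HL], a cuspidal representation of $GL_7$ with this pole and with Satake parameters in $G_2$ is the weak lift of a cusp form on $G^*$. So $m\ne0$.

In case (ii), let $K$ be the CM field of $\omega$. As in §4, we have $\mu_K=Y\boxplus Y^\vee$ with $Y$ cuspidal on $GL_3$. So $L^S(s,\Psi_K,\wedge^2)$ has a pole of order exactly 2 at $s=1$.

By [A13], the split group $SO_8$ has an everywhere generic cuspidal representation with parameter $\Psi$. Its central character is trivial by (L2). It therefore occurs in the restriction of a cuspidal representation $\Pi$ of $H$ [HS, Ch. 4]. We have $c(\Pi_v)=z_vc_v$, with $z_v$ in the kernel of $Spin_8\to SO_8$.

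Pulling $\Pi\circ\theta$ back to $SO_8$ gives a discrete generic parameter $\Psi^\sharp$. It has the same infinitesimal character as $\Psi$, and $c(\Psi^\sharp_v)=\pm c(\Psi_v)$. The signs disappear in tensor and exterior squares. So $\Psi^\sharp$ has three summands. It also satisfies $\Psi^\sharp\otimes\omega\simeq\Psi^\sharp$.

We claim that some summand of $\Psi^\sharp$ has odd rank. Otherwise the ranks are $2,2,4$. Let $\eta\ne1$ be the central character of a summand of rank 2. At unramified places where $\eta_v\neq1$, both $1$ and $-1$ are eigenvalues of $c(\Psi^\sharp_v)$. So $\Psi\otimes\eta\simeq\Psi$ by (2.1), and $\eta=\omega$.

It follows that each summand is $\omega$-invariant, and has base change of the form $Y'\boxplus Y'^c$. In rank 2 we have $Y'^c\simeq Y'^\vee$. The same holds in rank 4, because a self-dual $Y'$ would contradict (4.1). Then $L^S(s,\Psi^\sharp_K,\wedge^2)=L^S(s,\Psi_K,\wedge^2)$ has a pole of order at least 3. This contradiction proves the claim.

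Twist $\Pi$ by a quadratic character of the similitude so that the odd summand has trivial central character. Then $1$ is an eigenvalue of $c(\Psi^\sharp_v)$ for almost all $v$. Where $z_v\ne1$, this means that $-1$ is an eigenvalue of $c(\Psi_v)$. By (2.1), $z_vc_v$ and $c_v$ then have the same trace in all four fundamental representations of $Spin_8$, so they are conjugate. Hence $c(\Pi)=c$.

All outer conjugates of $\Pi$ now pull back to the parameter $\Psi$. By (L3), $\Pi_v$ is $\theta$-stable at each finite place. At a real place it is the unique generic discrete series with its infinitesimal character, so it is also $\theta$-stable. Lemma 7.1 gives $I_x^{H\theta}\ne0$. Hence $m\ne0$, and Theorem 2 is proved. ∎

## References

- [A96] J. Arthur, On local character relations, *Selecta Math.* 2 (1996).
- [A03] J. Arthur, A stable trace formula III, *Ann. of Math.* 158 (2003).
- [A13] J. Arthur, *The Endoscopic Classification of Representations*, AMS, 2013.
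- [AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, Local intertwining relations and co-tempered $A$-parameters of classical groups, arXiv:2410.13504.
- [BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, Potential automorphy and change of weight, *Ann. of Math.* 179 (2014).
- [BP] G. Boxer, V. Pilloni, Higher Coleman theory, arXiv:2110.10251.
- [BW] T. Berger, A. Weiss, Lafforgue pseudocharacters and parities of limits of Galois representations, arXiv:2009.13980.
- [CG] G. Chenevier, W. T. Gan, Triality and functoriality, arXiv:2510.21169.
- [Ch] G. Chenevier, Subgroups of Spin(7) or SO(7) with each element conjugate to some element of $G_2$, and applications to automorphic forms, arXiv:1606.02991.
- [CKPSS] J. Cogdell, H. Kim, I. Piatetski-Shapiro, F. Shahidi, Functoriality for the classical groups, *Publ. Math. IHÉS* 99 (2004).
- [De] P. Deligne, Variétés de Shimura, *Proc. Sympos. Pure Math.* 33, part 2 (1979).
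- [DHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang, Igusa stacks and the cohomology of Shimura varieties, arXiv:2408.01348.
- [DLLZ] H. Diao, K.-W. Lan, R. Liu, X. Zhu, Logarithmic Riemann–Hilbert correspondences for rigid varieties, *J. Amer. Math. Soc.* 36 (2023).
- [Du] T. Du et al., The triality of the twisted discrete trace formula for PGSO(8), arXiv:2603.18763.
- [FP] N. Fakhruddin, V. Pilloni, Hecke operators and the coherent cohomology of Shimura varieties, arXiv:1910.03790.
- [Ga] W. T. Gan, Triality and adjoint lifting for $GL_3$, arXiv:2512.08307.
- [GRS] D. Ginzburg, S. Rallis, D. Soudry, A tower of theta correspondences for $G_2$, *Duke Math. J.* 88 (1997).
- [GrS] B. Gross, G. Savin, Motives with Galois group of type $G_2$, *Compositio Math.* 114 (1998).
- [GS1] W. T. Gan, G. Savin, Howe duality and dichotomy for exceptional theta correspondences, arXiv:2102.00372.
- [GS2] W. T. Gan, G. Savin, The local Langlands conjecture for $G_2$, *Forum Math. Pi* 11 (2023).
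- [GuS] N. Gurevich, A. Segal, Poles of the standard $\mathcal L$-function of $G_2$ and the Rallis–Schiffmann lift, arXiv:1606.09069.
- [HD] C. Halleck-Dubé, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.
- [HL] J. Hundley, B. Liu, On automorphic descent from $GL_7$ to $G_2$, *J. Eur. Math. Soc.* 25 (2023).
- [HS] K. Hiraga, H. Saito, On $L$-packets for inner forms of $SL_n$, *Mem. Amer. Math. Soc.* 215 (2012).
- [Ja] J. C. Jantzen, Darstellungen halbeinfacher algebraischer Gruppen und zugeordnete kontravariante Formen, *Bonner Math. Schriften* 67 (1973).
- [KS] A. Kret, S. W. Shin, Galois representations for even general special orthogonal groups, arXiv:2010.08408.
- [Me] P. Mezo, Tempered spectral transfer in the twisted endoscopy of real groups, *J. Inst. Math. Jussieu* 15 (2016).
- [Mu] G. Muić, The unitary dual of $p$-adic $G_2$, *Duke Math. J.* 90 (1997).
- [MW] C. Mœglin, J.-L. Waldspurger, *Stabilisation de la formule des traces tordue*, Birkhäuser, 2016.
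- [PSW] S. Patrikis, A. Snowden, A. Wiles, Residual irreducibility of compatible systems, arXiv:1605.03936.
- [PT] S. Patrikis, R. Taylor, Automorphy and irreducibility of some $l$-adic representations, *Compositio Math.* 151 (2015).
- [Sa] S. Salamanca-Riba, On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case, *Duke Math. J.* 96 (1999).
- [Se] J.-P. Serre, Lettres à Ken Ribet (1981), *Œuvres* IV, Springer.
- [Seg] A. Segal, A family of new-way integrals for the standard $\mathcal L$-function of cuspidal representations of the exceptional group of type $G_2$, arXiv:1501.05558.
- [Sh] S. W. Shin, Weak transfer from classical groups to general linear groups, *Essent. Number Theory* 3 (2024).
- [Taï] O. Taïbi, Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups, *J. Eur. Math. Soc.* 21 (2019).
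- [Tak] Y. Takanashi, Endoscopic description of the local Langlands correspondence for $G_2$, arXiv:2609.19439.
- [Wu] Z. Wu, $S=T$ for Shimura varieties and moduli spaces of $p$-adic shtukas, arXiv:2110.10350.
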